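\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\TT{{\mathbb T}}
\def\XX{{\mathfrak X}}
\def\VV{{\mathfrak V}}
\def\ww{{\mathfrak w}}
\def\OO{{\mathcal O}}
\def\EE{{\mathcal E}}
\def\ii{{\rm i}}
\def\ee{{\rm e}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{On the Equivariant Kawamata--Orlov Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
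We construct a canonical derived equivalence for every crepant change of stability, with Deligne--Mumford quotients, on a smooth stack with abelian stabilizers of arbitrary rank and trivial generic stabilizer. It is compatible with all symmetries of the wall crossing. This proves the $K\to D$ conjecture for quotients of projective toric crepant resolutions by nonabelian groups, and for linear Calabi--Yau GIT quotients by groups whose identity component is a torus. Locally, the equivalence is transport along a path in the parameter space of the GKZ system.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}
Let $v_1,\ldots,v_n$ be vectors of a lattice $N$ on which some linear function $\deg$ takes the value $1$, and let $C$ be the cone that they generate. Each regular triangulation $\Sigma$ of their convex hull gives a smooth toric Deligne--Mumford stack $\PP_\Sigma$, crepant over $\Spec\C[C^\vee\cap N^\vee]$. The $K\to D$ conjecture of Bondal, Orlov and Kawamata \cite{BO,Kaw} predicts that crepant resolutions of the same singularity are derived equivalent. For the stacks $\PP_\Sigma$ this was proved in \cite{Kaw}. The work of Borisov, Horja and Han \cite{BHorja,BHan} on GKZ systems is guided by the expectation that these equivalences come from a family of categories over the whole space of GKZ parameters.

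\smallskip
Kawamata's proof joins two triangulations by a chain of flips, and this choice destroys symmetry. Suppose that a finite group $\Gamma$ of lattice automorphisms preserves $\Sigma$ and $\Sigma'$. Then $[\PP_\Sigma/\Gamma]$ and $[\PP_{\Sigma'}/\Gamma]$ are $K$-equivalent orbifolds, in general with nonabelian stabilizers. However, the $\Gamma$-invariant part of the secondary fan can lead from $\Sigma$ to $\Sigma'$ through a cone of arbitrarily large codimension, so there need not be an invariant chain of flips. In the complex parameter space, by contrast, there is always an invariant path. We use it to prove the conjecture in this setting.

\smallskip
The natural generality is that of variation of GIT quotients. We work over $\C$, and $D^b$ stands for the dg enhanced bounded derived category of coherent sheaves.

\begin{definition}\label{defwall}
An \emph{abelian crepant wall crossing} consists of a smooth connected algebraic stack $\XX$ of finite type, with affine diagonal and a good moduli space $Y$, and of two line bundles $\ell,\ell'$ on $\XX$, subject to the following conditions.
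\begin{enumerate}
\item The generic stabilizer of $\XX$ is trivial.
\item At each closed point the stabilizer is abelian, and its identity component acts trivially on the fiber of $\omega_\XX$.
\item The semistable loci $X,X'\subseteq\XX$ of $\ell,\ell'$ relative to $Y$ have finite stabilizers.
\end{enumerate}
\end{definition}

No bound is imposed on the dimension of the stabilizers, and no symmetry on their weights.

\medskip\noindent
{\bf Theorem \ref{main}.}
Every abelian crepant wall crossing determines a $Y$-linear equivalence $\Phi:D^b(X)\to D^b(X')$ with $\Phi(\OO_X)\cong\OO_{X'}$. If an affine algebraic group $H$ acts on $\XX$ and preserves the isomorphism classes of $\ell$ and $\ell'$, then $\Phi$ descends to an equivalence
$$D^b([X/H])\cong D^b([X'/H]).$$

Here are three special cases. We write $T$ for the torus $N\otimes\C^*$.

\medskip\noindent
{\bf Corollary \ref{cor}.}
\begin{enumerate}
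\item Suppose that the $v_i$ span $N_\R$. Let $\Gamma$ be a finite group of automorphisms of $N$ which permutes them and preserves two regular triangulations $\Sigma,\Sigma'$. Then $D^b([\PP_\Sigma/H])\cong D^b([\PP_{\Sigma'}/H])$ for every closed subgroup $H\subseteq T\rtimes\Gamma$.
\item Let $G\subseteq{\rm GL}(V)$ be a closed subgroup whose identity component is a torus in ${\rm SL}(V)$. Then all Deligne--Mumford stacks of the form $[V^{\rm ss}(\chi)/G]$, with $\chi$ a character of $G$, are derived equivalent.
\item Let $G\subseteq{\rm GL}_d(\C)$ be a finite group of monomial matrices, and let $A$ be its subgroup of diagonal matrices of determinant one. If $\PP_\Sigma$ is a projective toric crepant resolution of $\C^d/A$, possibly a stack, whose fan is $G$-invariant, then $D^b([\C^d/G])\cong D^b([\PP_\Sigma/(G/A)])$.
\end{enumerate}

\smallskip
The window theorems of Halpern-Leistner \cite{HL} and of Ballard, Favero and Katzarkov \cite{BFK} apply when the unstable strata on the two sides of a wall match in pairs. Halpern-Leistner and Sam \cite{HLS}, building on \v{S}penko and Van den Bergh \cite{SVdB}, treat quasi-symmetric representations, in which the weights on each line add up to zero. Section \ref{sec.ext} gives examples of every rank $r\geq2$ that are not quasi-symmetric and have only one wall. Part (3) is a form of the McKay correspondence that needs no bound on fiber dimensions, in contrast with \cite{BKR}.

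\smallskip
The idea of obtaining equivalences by moving the mirror is due to Kontsevich. It has been carried out with skeleta and stops for simple wall crossings \cite{ZhouVGIT}, quasi-symmetric tori \cite{HZ} and surfaces \cite{BHH}. The closest precedent is \cite{SVdBHMS}, where the fundamental group of the parameter space is shown to act on the derived category of the toric boundary divisor. We rely on Kuo's wrapped sheaves \cite{Kuo} and on the coherent-constructible correspondence \cite{FLTZ,Kuw}. Our use of nested stops is modeled on the invariance arguments of \cite{GPS}, see also \cite{ZhouLeg}. The appearance of the toric skeleton in the tropical limit goes back to \cite{GS}. We do not settle the conjecture for non-regular triangulations or for general connected reductive stabilizers.

\smallskip
Section \ref{sec.wrap} gives a criterion for shrinking a stop without changing its category. In Section \ref{sec.stops} we attach stops to the GKZ parameters and verify the criterion. Section \ref{sec.toric} constructs $\Phi$ for toric stacks. In Section \ref{sec.glue} we show that it is independent of toric coordinates and prove the results above. Section \ref{sec.ext} contains an example and some questions.

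\section{Wrapped sheaves}\label{sec.wrap}
Let $\TT$ be a compact real analytic manifold with cosphere bundle $S^*\TT$. We denote by $\Sh(\TT)$ the derived category of sheaves of complex vector spaces, and by ${\rm SS}(F)\subseteq S^*\TT$ the singular support at infinity.

By \cite{GKS}, a contact isotopy $\psi^t$ of $S^*\TT$ lifts to autoequivalences $K_{\psi^t}$ of $\Sh(\TT)$ which move singular supports by $\psi^t$. The family $K_{\psi^t}F$ depends only on the Hamiltonian near the trajectory of ${\rm SS}(F)$. If the Hamiltonian is nonnegative, there is a natural transformation ${\rm id}\to K_{\psi^1}$, the \emph{continuation map}, which is computed from this family.

\smallskip
Let $Z\subseteq S^*\TT$ be any closed set. Kuo's category $\ww(Z)$ is defined as follows \cite{Kuo}. Take the $\R$-constructible sheaves whose singular support misses $Z$, together with their images under isotopies compactly supported in the complement of $Z$. In the thick subcategory that they generate, invert the continuation maps of all nonnegative isotopies with such support. We need three properties.

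\begin{enumerate}
\item[(W1)] An inclusion $Z\supseteq Z'$ induces a functor $\ww(Z)\to\ww(Z')$. For a decreasing sequence of closed sets, $\ww(\bigcap Z_k)=\varinjlim\ww(Z_k)$.
\item[(W2)] For any contact isotopy, $K_{\psi^1}$ induces an equivalence $\ww(Z)\to\ww(\psi^1Z)$.
\item[(W3)] Let $\Lambda$ be closed, subanalytic and isotropic, and let $\Sh_\Lambda(\TT)$ consist of the sheaves with ${\rm SS}(F)\subseteq\Lambda$. The left adjoint of $\Sh_\Lambda(\TT)\hookrightarrow\Sh(\TT)$ identifies $\ww(\Lambda)$ with the compact objects of $\Sh_\Lambda(\TT)$.
\end{enumerate}

Property (W1) holds because a compact set that misses $\bigcap Z_k$ misses some $Z_k$. For (W2), conjugation preserves nonnegative isotopies. Generators go to generators, since $\psi^t$ differs from a real analytic isotopy by an arbitrarily small one, which can be cut off away from the stop. Property (W3) is \cite[Theorems 1.2 and 1.3]{Kuo}.

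\smallskip
We call an inclusion $Z\supseteq Z'$ \emph{inessential} if it induces an equivalence. We will use the two-out-of-six rule: if $Z_0\supseteq Z_1\supseteq Z_2\supseteq Z_3$, and both $Z_0\supseteq Z_2$ and $Z_1\supseteq Z_3$ are inessential, then so are all three steps.

\begin{lemma}\label{monotone}
Let $\psi^t$ be the flow of a contact Hamiltonian which does not change sign. If $\psi^tZ\subseteq Z$ for all $t\geq0$, then $Z\supseteq\psi^1Z$ is inessential.
\end{lemma}

\begin{proof}
Suppose that the Hamiltonian is nonnegative, and let $F$ be a generator of $\ww(Z)$. For $0\leq t\leq1$ we have $\psi^1Z\subseteq\psi^tZ$, so the compact set $\bigcup_{0\le t\le1}\psi^t({\rm SS}(F))$ misses $\psi^1Z$. We can therefore cut off the Hamiltonian near $\psi^1Z$ without changing the map $F\to K_{\psi^1}F$, which shows that this map is invertible in $\ww(\psi^1Z)$. Hence the natural transformation ${\rm id}\to K_{\psi^1}$ identifies the functor of (W1) with the equivalence of (W2). In the nonpositive case we argue in the same way with $K_{\psi^1}\to{\rm id}$.
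\end{proof}

\begin{proposition}\label{criterion}
Let $g:S^*\TT\to\R$ be continuous, and smooth on $g^{-1}(J)$ for an open interval $J$. Let $\psi_+^t,\psi_-^t$ be the flows of two contact Hamiltonians, neither of which changes sign. Suppose that at each point of $g^{-1}(J)$ the derivatives of $g$ along the two flows are nonnegative and not both zero. Then $\{g\geq c\}\supseteq\{g\geq c'\}$ is inessential for all $c<c'$ in $J$.
\end{proposition}

\begin{proof}
Denote the two sets by $Z$ and $Z'$, and put $\psi=\psi^1_+\psi^1_-$. For $t\ge0$ both flows map every set $\{g\geq b\}$ with $b\in J$ into itself. By Lemma \ref{monotone} and (W2), the inclusions $Z\supseteq\psi_+^1Z\supseteq\psi Z$ are inessential. So are $Z\supseteq\psi^kZ$ and $Z'\supseteq\psi^kZ'$ for every $k$.

On the compact set $\{c\leq g\leq c'\}$ we have $g\circ\psi>g$. Indeed, if $g$ stays constant along the first flow, then its derivative along the second one is positive at the endpoint. It follows that $\psi^kZ\subseteq Z'$ for some $k$. Now apply two-out-of-six to $Z\supseteq Z'\supseteq\psi^kZ\supseteq\psi^kZ'$.
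\end{proof}

\section{Stops attached to the GKZ parameters}\label{sec.stops}
By a \emph{configuration} we mean a lattice $N$, with dual $M$, and vectors $v_1,\ldots,v_n\in N$ on which some $\deg\in M_\Q$ equals $1$. The vectors may repeat and need not span $N_\R$. Let $P$ be their convex hull. A face of $P$ gives a configuration in the same lattice. We put $\TT=M_\R/2\pi M$ and regard $\TT\times P$ as a subset of $S^*\TT$.

\smallskip
For $p\in P$ consider the polytope $\Delta_p=\{s\in\R^n_{\geq0}:\sum s_iv_i=p\}$. It depends continuously on $p$, and $\sum s_i=1$ on it. We call $h\in\R^n$ \emph{generic} if $\sum h_is_i$ has a unique minimum point on every $\Delta_p$. The supports of these points are then the simplices of a regular triangulation $\Sigma$, and we denote the minimum point by $w^\Sigma(p)$.

For $x\in(\C^*)^n$ let $s(p)$ be the minimum point on $\Delta_p$ of the strictly convex function $\sum s_i\log(s_i/|x_i|)$, and put $w^x_i(p)=s_i(p)x_i/|x_i|$. By the method of Lagrange multipliers, as $p$ runs through the relative interior of a face $F$, the vector $s(p)$ runs through the vectors with sum $1$ of the form
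\begin{equation}\label{birch}
s_i=|x_i|\ee^{\langle u,v_i\rangle}\text{ for }v_i\in F,\qquad s_i=0\text{ for }v_i\notin F,\qquad u\in M_\R.
\end{equation}

Unique minimum points depend continuously on parameters. Thus $w^\Sigma$ is continuous and $w^x(p)$ is continuous in $(x,p)$. Dividing the function to be minimized by $L$, we also see that
\begin{equation}\label{tropical}
w^x\to w^\Sigma\ \text{ uniformly on }P,\quad\text{if }x_i=\ee^{-L(h_i+o(1))}>0\text{ and }L\to+\infty.
\end{equation}

\begin{definition}
The maps $w^x$ and $w^\Sigma$ from $P$ to $\C^n$ are called \emph{amplitudes}, and are given the uniform topology. For an amplitude $w$ we define on $\TT\times P$
$$
W(\theta,p)=\sum_iw_i(p)\ee^{\ii\langle\theta,v_i\rangle},\qquad
\Xi(\theta,p)=\sum_iw_i(p)\ee^{\ii\langle\theta,v_i\rangle}(v_i-p).
$$
We put $Z(w,c)=\{\re W\geq c\}\subseteq\TT\times P$, and we let $\kappa(w)$ be the minimum of $|W|$ on the set $\{\Xi=0\}$. The amplitude is \emph{nondegenerate} if $\kappa(w)>0$.
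\end{definition}

We have $|W|\leq1$, and $\Xi$ vanishes over the vertices of $P$, so $0\le\kappa\le1$. By compactness, $\kappa$ is lower semicontinuous.

By \eqref{birch}, $w^x$ is degenerate exactly when $\sum_{v_i\in F}x_iz^{v_i}v_i=0$ for some nonempty face $F$ and some $z\in M\otimes\C^*$. This is the vanishing of the principal $A$-determinant of \cite{GKZ}. It is a Zariski closed condition on $x$, because it says that the linear forms $\sum_i x_i\langle m,v_i\rangle y_i$, $m\in M$, have a common zero on the closure of $\{(z^{v_1}:\cdots:z^{v_n})\}$ in $\PP^{n-1}$.

For $w^\Sigma$, the vectors $v_i$ with $w_i^\Sigma(p)>0$ are linearly independent. So $\Xi=0$ forces $\ee^{\ii\langle\theta,v_i\rangle}=W$ for all of them, and $\kappa(w^\Sigma)=1$.

\smallskip
The following is the main analytic statement of the paper.

\begin{proposition}\label{tame}
For every amplitude $w$ and all $0<c<c'<\kappa(w)$, the inclusion $Z(w,c)\supseteq Z(w,c')$ is inessential.
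\end{proposition}

\begin{proof}
We first treat $w=w^x$. The function $W$ is defined only over $P$ and need not be smooth at the boundary, so we approximate it.

Choose $e\in N_\R$ of degree $1$. Identify $M^0=e^\perp\subseteq M_\R$ with its dual $N^0=\ker(\deg)\subseteq N_\R$ by a Euclidean norm. For $u\in M^0$ and $\eps>0$ put
\begin{gather*}
\varphi_0(u)=\log\sum_i|x_i|\ee^{\langle u,v_i\rangle},\qquad\varphi(u)=\varphi_0(u)+\tfrac\eps2|u|^2,\\
\sigma_i(u)=|x_i|\ee^{\langle u,v_i\rangle-\varphi_0(u)},\qquad\mu(u)=\sum_i\sigma_i(u)v_i\in P.
\end{gather*}
Since $\varphi$ is strongly convex, the map $u\mapsto p=e+d\varphi(u)=\mu(u)+\eps u$ is a diffeomorphism onto the hyperplane $\{\deg=1\}$. On the open subset $\TT\times\{\deg=1\}$ of $S^*\TT$ we define
$$
W_\eps=\sum_ix_i\ee^{\langle u+\ii\theta,v_i\rangle-\varphi(u)},\qquad
\Xi_\eps=\sum_ix_i\ee^{\langle u+\ii\theta,v_i\rangle-\varphi(u)}(v_i-p).
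$$
By \eqref{birch} we have $s(\mu(u))=\sigma(u)$, and therefore
\begin{equation}\label{approx}
W_\eps=\ee^{-\eps|u|^2/2}\,W(\theta,\mu),\qquad
\Xi_\eps=\ee^{-\eps|u|^2/2}\big(\Xi(\theta,\mu)-\eps u\,W(\theta,\mu)\big).
\end{equation}
In particular, $W_\eps$ extends by zero to a continuous function on $S^*\TT$.

\smallskip\noindent
\emph{Step 1: the limit $\eps\to0$.} We claim the following.
\begin{enumerate}
\item[(a)] $W_\eps\to W$ uniformly on $\TT\times P$.
\item[(b)] For $b>0$, any neighborhood of $Z(w,b)$ contains $\{\re W_\eps\geq b-\delta\}$ once $\eps$ and $\delta$ are small enough.
\item[(c)] For any compact interval $\bar J\subset(0,\kappa(w))$ and all small $\eps$, the vector $\Xi_\eps$ does not vanish where $|W_\eps|\in\bar J$.
\end{enumerate}

Consider a sequence of pairs $(\eps,u)$ with $\eps\to0$ and $\eps|u|^2$ bounded, so that $\eps u\to0$. After passing to a subsequence, $\langle u,v_i\rangle$ is maximal at a fixed index $j$, and each gap $d_i=\langle u,v_j-v_i\rangle$ either stays bounded or tends to $+\infty$. Subtract from $u$ a bounded vector that has the same bounded gaps, and call the result $\tilde u$. Each of its gaps $\tilde d_i$ is zero or tends to $+\infty$. Since $\sigma_i(u)=O(\ee^{-d_i})$, we get $\sigma_i\tilde d_i\to0$ and $\langle\tilde u,v_j-\mu\rangle\to0$. Consequently,
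\begin{equation}\label{gaps}
\begin{gathered}
\eps|u|^2=\langle\tilde u,\eps u\rangle+o(1),\\
\max_{p\in P}\langle\tilde u,p-\mu\rangle\to0,\qquad
\sum_i\sigma_i|\langle\tilde u,v_i-\mu\rangle|\to0.
\end{gathered}
\end{equation}

To prove (a), take a sequence with $p=\mu+\eps u\in P$. Then $\eps|u|^2=\langle u,p-\mu\rangle\leq\sum\sigma_id_i$ is bounded. The first two parts of \eqref{gaps} give $\eps|u|^2\to0$. As $p-\mu\to0$, the claim follows from \eqref{approx}.

To prove (b), take a sequence of points with $\liminf\re W_\eps\geq b$. Then $\eps|u|^2$ is bounded by \eqref{approx}, so $p-\mu\to0$. Moreover, $\re W(\theta,\mu)\geq\re W_\eps$ once the latter is positive. Hence all limit points lie in $Z(w,b)$.

If (c) fails, there is a sequence with $|W_\eps|\in\bar J$ and $\Xi(\theta,\mu)=\eps u\,W(\theta,\mu)$. Along it $\eps|u|^2$ is bounded and $|W(\theta,\mu)|$ is bounded away from zero. Pairing the equation with $\tilde u$ and using the first and last parts of \eqref{gaps}, we obtain $\eps|u|^2\to0$. A limit point then satisfies $\Xi=0$ and $|W|\in\bar J$, contrary to the definition of $\kappa(w)$.

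\smallskip\noindent
\emph{Step 2: two flows.} Write $\theta=\vartheta+\tau\deg$ with $\vartheta\in M^0$, and write a covector of positive degree as $r(e+q)$ with $r>0$ and $q\in N^0$. Let $B$ be the inverse of the Hessian of $\varphi$, which is positive definite. Then
$$
\partial_\tau W_\eps=\ii W_\eps,\qquad\partial_\vartheta W_\eps=\ii(\Xi_\eps+qW_\eps),\qquad\partial_qW_\eps=B\,\Xi_\eps.
$$
For a smooth function $\rho:\R\to\R$, the flow of the homogeneous Hamiltonian $-r\rho(\im W_\eps)$ is given by
$$
\dot\vartheta=-\rho'B\im\Xi_\eps,\qquad\dot\tau=-\rho+\rho'\langle B\im\Xi_\eps,q\rangle,\qquad\dot q=\rho'\re\Xi_\eps.
$$
Substitution gives $\dot W_\eps=\rho'\langle B\,\Xi_\eps,\overline{\Xi}_\eps\rangle-\ii\rho W_\eps$. With $y=\im W_\eps$, this means that
\begin{equation}\label{lyap}
\frac{d}{dt}\re W_\eps=\rho'(y)\langle B\,\Xi_\eps,\overline{\Xi}_\eps\rangle+y\rho(y).
\end{equation}

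Fix an open interval $J\supset[c,c']$ with $\bar J\subset(0,\kappa(w))$, and take $\eps$ as in (c). By compactness there is $\eta>0$ such that $\langle B\,\Xi_\eps,\overline{\Xi}_\eps\rangle>\eta^3$ wherever $\re W_\eps\in\bar J$ and $|y|\leq\eta$. Put $\rho_+(y)=\exp(-1/(y+\eta))$ for $y>-\eta$ and $\rho_+(y)=0$ otherwise. On $(-\eta,0]$ we have $\rho_+'\geq\rho_+/\eta^2$. Thus, where $\re W_\eps\in\bar J$, the expression \eqref{lyap} for $\rho_+$ is positive if $y>-\eta$ and zero otherwise. For $\rho_-(y)=-\rho_+(-y)$ it is positive if $y<\eta$ and zero otherwise.

Cut off both Hamiltonians outside a neighborhood of the compact set $\{\re W_\eps\geq\min\bar J\}$. Proposition \ref{criterion} shows that $\{\re W_\eps\geq b\}\supseteq\{\re W_\eps\geq b'\}$ is inessential for all $b<b'$ in $J$.

\smallskip\noindent
\emph{Step 3: conclusion.} By (a) and (b) we can choose successively $\delta_k\to0$ and $\eps_k\to0$ so that the sets $\{\re W_{\eps_k}\geq b-\delta_k\}$ form a decreasing sequence of neighborhoods of $Z(w,b)$ with intersection $Z(w,b)$, both for $b=c$ and for $b=c'$. Step 2 and (W1) prove the proposition for $w^x$.

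For $w=w^\Sigma$, use \eqref{tropical} to choose amplitudes $w_k=w^{x_k}$ whose functions $W$ differ from that of $w$ by at most $4^{-k}$, with $\kappa(w_k)\to1$. The sets $Z(w_k,b-2\cdot4^{-k})$ decrease to $Z(w,b)$, and we apply (W1) once more.
\end{proof}

For a nondegenerate $w$ we can now write $\ww(w)$ for the category $\ww(Z(w,c))$, with any $0<c<\kappa(w)$. If $F$ is a face, then $w|_F$ is an amplitude of $F$, with $\kappa(w|_F)\geq\kappa(w)$ and $Z(w|_F,c)=Z(w,c)\cap(\TT\times F)$. So there is a \emph{restriction functor} $\ww(w)\to\ww(w|_F)$. We allow the empty face, for which the stop is empty.

\begin{corollary}\label{transport}
A path $w_t$, $0\le t\le1$, of nondegenerate amplitudes induces an equivalence $\ww(w_0)\to\ww(w_1)$. Up to isomorphism it depends only on the homotopy class of the path, and it commutes with restriction to faces.
\end{corollary}

\begin{proof}
Suppose that the functions $W$ of $w$ and $w'$ differ by at most $\delta$, and that $c>0$ satisfies $c+3\delta<\min(\kappa(w),\kappa(w'))$. Then
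$$Z(w,c)\supseteq Z(w',c+\delta)\supseteq Z(w,c+2\delta)\supseteq Z(w',c+3\delta).$$
By Proposition \ref{tame} and two-out-of-six, the first inclusion gives an equivalence $\ww(w)\to\ww(w')$. Since it is induced by an inclusion, it does not depend on $c$ and $\delta$ and it commutes with restriction. For the same reason, these equivalences are compatible with composition for any three sufficiently close amplitudes. On a compact family $\kappa$ has a positive lower bound, so it remains to subdivide the path, or the homotopy, finely enough.
\end{proof}

\section{The toric equivalence}\label{sec.toric}
We begin with a general fact about linear functors. By a \emph{resolution} of a normal variety we mean a smooth Deligne--Mumford stack that is proper and birational over it.

\begin{lemma}\label{linear}
Let $X,X'$ be resolutions of a normal affine variety $\Spec A$. Their Hochschild cohomology vanishes in negative degrees and equals $A$ in degree zero. An equivalence $\Phi:D^b(X)\to D^b(X')$ has an $A$-linear structure if and only if it induces the identity of $A$, and this structure is unique up to a contractible choice. The space of pairs consisting of an $A$-linear equivalence and an isomorphism $\Phi(\OO)\cong\OO$ is discrete, with one point for each isomorphism class of such $\Phi$.
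\end{lemma}

\begin{proof}
Hochschild cohomology is the self-Ext algebra of the sheaf $\Delta_*\OO$. \'Etale locally, this sheaf is the sum of the structure sheaves of the graphs of the elements of a finite group that acts faithfully. So its endomorphisms are the regular functions, which form the ring $A$.

An $A$-linear structure on a dg category is a map of $E_2$-algebras from $A$ to its Hochschild cochains \cite[Sections 4.8 and 5.3]{HA}. In the absence of negative cohomology, the space of such maps is the set of algebra homomorphisms to $HH^0$. This gives the second claim. Finally, the automorphisms of $\Phi$ form the discrete group $A^\times$, which acts simply transitively on the isomorphisms $\Phi(\OO)\cong\OO$.
\end{proof}

Return to a configuration, and put $R=\C[C^\vee\cap M]$. A face $F$ gives an open subset $\Spec R_F\subseteq\Spec R$, which is $T$ for the empty face. For a regular triangulation $\Sigma$ consider
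$$
\Lambda_\Sigma=Z(w^\Sigma,1)=\{(\theta,p):\langle\theta,v_i\rangle\in2\pi\Z\text{ whenever }w_i^\Sigma(p)>0\}.
$$
This is the skeleton of \cite{FLTZ}, up to the sign of the covectors. Kuwagaki's theorem \cite{Kuw} gives an equivalence
\begin{equation}\label{ccc}
D_{\rm qc}(\PP_\Sigma)\cong\Sh_{\Lambda_\Sigma}(\TT).
\end{equation}
It is glued from canonical equivalences for the affine charts. In particular, it is natural under isomorphisms of stacky fans, and it takes pushforward from an open toric substack to the inclusion of the corresponding sheaf categories.

We normalize \eqref{ccc} as in \cite{FLTZ}. On the chart of a simplex $I$, consider the line bundle whose sections are spanned by the $m\in M$ with $\langle m,v_i\rangle\geq a_i$ for $i\in I$. Up to a fixed shift, it corresponds to the proper pushforward to $\TT$ of the constant sheaf on the open cone $\{\theta:\langle\theta,v_i\rangle<-2\pi a_i,\ i\in I\}$. Put $\theta_0=-\pi\deg$. The cone contains $\theta_0-2\pi m$ exactly when $m$ is a section. Hence the stalk at $\theta_0$ corresponds to $R\Gamma$, up to the same shift.

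By Proposition \ref{tame}, (W1), (W3) and \eqref{ccc}, we obtain
\begin{equation}\label{ends}
\ww(w^\Sigma)\cong\ww(\Lambda_\Sigma)\cong D^b(\PP_\Sigma).
\end{equation}
Passing to left adjoints, we see that restriction to a face $F$ corresponds to restriction to the preimage of $\Spec R_F$. Objects of $\Sh_{\Lambda_\Sigma}(\TT)$ are locally constant near $\theta_0$, so the skyscraper $\C_{\theta_0}$ corepresents a shift of the stalk. Under \eqref{ends} it therefore corresponds to $\OO[k]$, with $k$ independent of $\Sigma$.

\smallskip
Let $h,h'\in\R^n$ be generic, with triangulations $\Sigma,\Sigma'$. Consider the holomorphic curve
\begin{equation}\label{path}
x_i(\zeta)=\exp\big(-\ee^{-\zeta}h_i-\ee^{\zeta}h'_i\big),\qquad\zeta\in\C.
\end{equation}
By \eqref{tropical}, its amplitude tends to $w^\Sigma$ and to $w^{\Sigma'}$ as $\zeta$ tends to $-\infty$ and to $+\infty$ along the real line. It is thus nondegenerate for real $\zeta$ of large absolute value. The degenerate values of $\zeta$ then form a proper analytic subset of $\C$, and only finitely many of them are real.

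\begin{definition}\label{defPhi}
Follow the real line from $-\infty$ to $+\infty$, passing above each degenerate value along a sufficiently small half-circle. We denote by
$$\Phi_{h,h'}:D^b(\PP_\Sigma)\to D^b(\PP_{\Sigma'})$$
the equivalence given by Corollary \ref{transport} and \eqref{ends}.
\end{definition}

\begin{proposition}\label{toric}
The equivalence $\Phi_{h,h'}$ has the following properties.
\begin{enumerate}
\item It is $R$-linear and sends $\OO$ to $\OO$.
\item Its isomorphism class is natural under isomorphisms of configurations, including renumbering. It does not change when a vector $(\langle m,v_i\rangle)_i$ with $m\in M_\R$ is added to $h$ or to $h'$.
\item Its base change to $\Spec R_F$ is $\Phi_{h|_F,h'|_F}$. For the empty face it is the identity.
\end{enumerate}
\end{proposition}

\begin{proof}
The restriction of our path to a face is homotopic to the path of that face, since it differs from it only by half-circles around nondegenerate values. So $\Phi_{h,h'}$ and $\Phi_{h|_F,h'|_F}$ commute with the restriction functors. For the empty face the transport is the identity. Hence $\Phi_{h,h'}$ induces the identity of $R\subseteq\C[M]$, and it is $R$-linear by Lemma \ref{linear}. Restriction to an open substack is a localization, so (3) follows as well.

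If the half-circles are small, then $\re x_i>0$ along the whole path. In this case $\re W(\theta_0,p)=-\sum\re w_i(p)<0$. So $\C_{\theta_0}$ is an object of all the categories in the proof of Corollary \ref{transport}, and all the functors there send it to itself. This completes (1).

Naturality in (2) holds because all the constructions are natural. Adding $t\langle m,v_i\rangle$ to $h_i$ or $h_i'$ multiplies $x(\zeta)$ by a point of the form $(z^{v_i})_i$. This changes neither the set of degenerate values nor the amplitudes at real $\zeta$. As $t$ goes from $0$ to $1$ we obtain a homotopy of paths, which completes (2).
\end{proof}

\section{Gluing and descent}\label{sec.glue}
Fix an abelian crepant wall crossing. In this section we show that the equivalences $\Phi_{h,h'}$ do not depend on the local toric structure.

\smallskip
A configuration defines a stack $\VV=[(\C^n\times T)/(\C^*)^n]$, where the group acts on $T$ through the cocharacters $-v_i$. Its good moduli space is $\Spec R$. Setting the coordinates outside a face $F$ equal to $1$ identifies the preimage of $\Spec R_F$ with the stack of the configuration $F$. A vector $h\in\Z^n$ gives a line bundle on $\VV$. A point is semistable for it if and only if its vanishing coordinates lie in $\{i:\langle m,v_i\rangle=h_i\}$ for some $m\in M_\Q$ that satisfies $\langle m,v_i\rangle\le h_i$ for all $i$. By linear programming duality, the semistable locus has finite stabilizers exactly when $h$ is generic, and it is then $\PP_\Sigma$.

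If the $v_i$ span $N_\R$, then $\VV=[V/D]$, where $V=\C^n$ and $D=\ker((\C^*)^n\to T)$. Conversely, let a diagonalizable group $D$ act faithfully on $\C^n$, with identity component in ${\rm SL}_n$. Take for $M\subseteq\Z^n$ the lattice of invariant Laurent monomials and for the $v_i$ the coordinate functions on $M$. This is a configuration, with $\deg=(1,\ldots,1)$, and its stack is $[\C^n/D]$.

\begin{definition}
A \emph{chart} consists of a spanning configuration, an affine scheme $U$ with \'etale maps to $Y$ and to $\Spec R$, and an isomorphism $\XX_U\cong\VV\times_{\Spec R}U$ over $U$ under which $\ell$ and $\ell'$ come from some $h,h'\in\Z^n$. It is \emph{centered} at a closed point $u\in U$ if the image of $u$ in $\Spec R$ is the image of a $D$-fixed point of $V$.
\end{definition}

Charts cover $Y$. Indeed, by \cite[Theorem 4.12]{AHR}, each closed point of $Y$ has an \'etale neighborhood $U$ with $\XX_U=[\widetilde U/D]$, where $\widetilde U$ is affine and $D$ is the stabilizer of the corresponding closed point $z$ of $\XX$. The group $D$ is reductive and abelian, hence diagonalizable. Choose an equivariant map $\widetilde U\to T_z\widetilde U$ which is \'etale at the fixed point $z$. Luna's fundamental lemma \cite{Luna} says that an equivariant map which is \'etale at a fixed point is, over a neighborhood in the quotient, the base change of an \'etale map of quotients. After shrinking $U$, a line bundle on $\XX_U$ is given by its character at $z$, since an eigenvector in the fiber lifts to a semi-invariant section. The conditions of Definition \ref{defwall} now show that we have a chart, with $h$ and $h'$ generic.

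\smallskip
For a scheme $U$ smooth over $Y$, let $\EE(U)$ be the set of isomorphism classes of $U$-linear equivalences $D^b(X_U)\to D^b(X'_U)$ that send $\OO$ to $\OO$. Linear dg categories and functors satisfy smooth descent \cite{Toen}. Together with the last claim of Lemma \ref{linear}, this shows that $\EE$ is a sheaf of sets in the smooth topology. Each chart gives a section of $\EE$ by base change of $\Phi_{h,h'}$.

\begin{lemma}\label{rigid}
Let $U$ be \'etale over $Y$, let $S$ be a smooth variety, and let $\Omega\subseteq U\times S$ be open. If the base changes of $\Phi_1,\Phi_2\in\EE(\Omega)$ to the slice over $s\in S$ agree near a closed point $(u,s)$, then $\Phi_1$ and $\Phi_2$ agree near $(u,s)$.
\end{lemma}

\begin{proof}
We may assume that $U$ carries a chart and that $\Omega$ is affine. Put $\Psi=\Phi_2^{-1}\Phi_1$, and fix an isomorphism $\iota:\Psi(\OO)\cong\OO$. The map $X_\Omega\to\Omega$ is an isomorphism over the preimage of $T$, so there $\iota$ determines an isomorphism $\gamma:\Psi\cong{\rm id}$.

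We first work over the local ring $A$ of $\Omega$ at $(u,s)$. Let $L$ be the line bundle of a character of $D$. The perfect complex $\Psi(L)$ restricts to $L$ on the slice. It is therefore a line bundle near the closed fiber, and hence everywhere, by properness. So $\gamma$ identifies $\Psi(L)$ with $L(E)$, for a divisor $E$ supported on the toric boundary. On the slice, $\gamma$ extends to an isomorphism of functors, so $E$ restricts to the zero divisor. The boundary has normal crossings relative to $S$, and each of its components meets the closed fiber. It follows that $E=0$. Thus $\gamma$ extends to isomorphisms $\Psi(L)\cong L$. They commute with all maps between these line bundles, as can be checked on a dense open set.

On $\XX_A$ these line bundles have no higher Ext groups and generate the derived category. So $D^b(\XX_A)$ is the category of perfect modules over the ordinary category $\mathcal L$ that they form. Line bundles on $X_A$ have no negative Ext groups, so a functor from $\mathcal L$ to them is determined by its effect on objects and morphisms. Hence the restriction $D^b(\XX_A)\to D^b(X_A)$ is isomorphic to its composition with $\Psi$. Since it is a localization, $\Psi\cong{\rm id}$ over $A$.

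To spread out this isomorphism, let $\mathcal A$ be the endomorphism dg algebra of a generator of $D^b(X_\Omega)$, and let $\mathcal B$ be the bimodule that represents $\Psi$. As $X_\Omega$ is smooth and separated, $\mathcal A$ is a perfect bimodule over $\C$. So the isomorphism over $A$ comes from a bimodule map $\mathcal A\to\mathcal B$ defined over a neighborhood of $(u,s)$. By properness its cone has coherent cohomology on the base, and hence vanishes over a smaller neighborhood.
\end{proof}

\begin{proposition}\label{charts}
The sections of $\EE$ given by any two charts agree on the overlap.
\end{proposition}

\begin{proof}
We may assume that the charts have the same $U$, and it suffices to compare the germs at a closed point $u$.

\smallskip
We first replace each chart by a centered one. The image of $u$ lies in the closed torus orbit of $\Spec R_F$ for some face $F$. Add to the configuration $F$ lattice vectors that map to a basis of $N/(N\cap\R F)$, and extend $h|_F$ and $h'|_F$ by zero. The result is a spanning configuration with $F$ as a face, so it gives another chart near $u$. By Proposition \ref{toric}(3), the germ of the section is unchanged. The new group $D$ acts trivially on the added coordinates, and the closed orbit of $\Spec R_F$ comes from the points at which all other coordinates vanish. So the new chart is centered at $u$.

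\smallskip
In a centered chart, $D$ is the stabilizer of the closed point of $\XX_U$ over $u$, and $V$ is its normal representation. The characters defined by $h$ and $h'$ are the fibers of $\ell$ and $\ell'$. After a renumbering, the two charts therefore have the same configuration. By Proposition \ref{toric}(2) we may assume that they also have the same $h$ and $h'$.

The two $D$-torsors over $\XX_U$ agree on the residual gerbe of the closed point. They become isomorphic over an \'etale neighborhood of $u$, because line bundles near this point are determined by their characters and units have roots \'etale locally. Let $\widetilde U$ be the common total space and $z$ its fixed point over $u$. The charts are now two equivariant \'etale maps $f_0,f_1:\widetilde U\to V$. Put
$$f_s=(1-s)f_0+sf_1,$$
and let $S\subseteq\C$ be the set where the differential of $f_s$ at $z$ is invertible. It is Zariski open and contains $0$ and $1$.

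By Luna's lemma, the map $\widetilde U\times S\to V\times S$ is the base change of an \'etale map of quotients over an open set $\Omega\subseteq U\times S$ that contains $\{u\}\times S$. Base change of $\Phi_{h,h'}$ along $\Omega\to\Spec R$ gives a section of $\EE(\Omega)$. Its restriction $\Phi_s$ to the slice over $s$ is the section of the chart $f_s$. For any $s_0\in S$, apply Lemma \ref{rigid} to this section and to the constant family with value $\Phi_{s_0}$. We see that the germ of $\Phi_s$ at $u$ is locally constant in $s$. Since $S$ is connected, the germs of $\Phi_0$ and $\Phi_1$ coincide.
\end{proof}

\begin{theorem}\label{main}
Every abelian crepant wall crossing determines a $Y$-linear equivalence $\Phi:D^b(X)\to D^b(X')$ with $\Phi(\OO_X)\cong\OO_{X'}$. If an affine algebraic group $H$ acts on $\XX$ and preserves the isomorphism classes of $\ell$ and $\ell'$, then $\Phi$ descends to an equivalence
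$$D^b([X/H])\cong D^b([X'/H]).$$
\end{theorem}

\begin{proof}
By Proposition \ref{charts}, the sections given by the charts glue to $\Phi\in\EE(Y)$. The group $H$ acts on $X$, $X'$ and $Y$. Each of its closed points takes charts to charts, and so fixes $\Phi$. Thus the pullbacks of $\Phi$ along the projection and the action map $Y\times H\to Y$ agree on every slice. They are equal by Lemma \ref{rigid}.

The sheaf $\EE$ can be defined in the same way on schemes smooth over $[Y/H]$, using $[X/H]$ and $[X'/H]$. It is still a sheaf of sets by Lemma \ref{linear}, so there is no cocycle condition to check. Hence $\Phi$ descends along the smooth cover $Y\to[Y/H]$.
\end{proof}

\begin{corollary}\label{cor}
Statements (1), (2) and (3) of the introduction hold.
\end{corollary}

\begin{proof}
For (1), the vectors $h$ that define a given triangulation form an open rational convex cone. By averaging, we may choose $h$ and $h'$ integral and $\Gamma$-invariant. Apply the theorem to $\XX=\VV$.

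For (2), let $G^\circ$ be the identity component, and apply the theorem to $\XX=[V/G^\circ]$ and $H=G/G^\circ$. Semistability for $G$ is the same as for $G^\circ$.

For (3), take the configuration of all lattice points of the junior simplex of $\C^d/A$. Its trivial triangulation gives $[\C^d/A]$. The group $G/A$ embeds in $T\rtimes\Gamma$, where $\Gamma$ is the image of $G$ in the symmetric group, so (1) applies.
\end{proof}

\section{Extensions and open questions}\label{sec.ext}
Since $\Phi$ is linear, it survives arbitrary derived base change on $Y$. For example, let $f$ be a nonzero $H$-invariant function on $Y$. Its zero loci in $[X/H]$ and $[X'/H]$ then have equivalent categories of perfect complexes.

\smallskip
Here is the example mentioned in the introduction. Let $r\geq2$ and $a>b\geq1$, and denote the basic characters of $(\C^*)^r$ by $\epsilon_j$, $j\in\Z/r$. Let $V$ contain each weight $\epsilon_j$ with multiplicity $a-b$ and each weight $-a\epsilon_j+b\epsilon_{j+1}$ once. The weights add up to zero, and the action extends to $G=(\C^*)^r\rtimes\Z/r$. The representation is not quasi-symmetric, because the line through $\epsilon_1$ carries only positive weights.

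Up to torsion, the characters of $G$ are the multiples of $\chi=\sum\epsilon_j$. So the only wall is the origin, where the stabilizer has rank $r$. Every weight has at most one positive and at most one negative coordinate. Hence neither $\chi$ nor $-\chi$ lies in a cone spanned by fewer than $r$ weights, and both quotients are Deligne--Mumford stacks. The quotient for $-\chi$ is that of $\C^{r(a-b)}$ by a finite group of order $r(a^r-b^r)$. By Corollary \ref{cor}, it is derived equivalent to the quotient for $\chi$.

\medskip
{\bf Further directions.}
Our argument leaves the following questions open.

\begin{itemize}
\item Does Theorem \ref{main} hold for arbitrary reductive stabilizers? Section \ref{sec.stops} depends on the toric structure of the local models, and we know of no replacement for it.

\item Is $D^b(\PP_\Sigma)$ independent of $\Sigma$ when non-regular triangulations are allowed? Barycentric coordinates still define a map $w^\Sigma$, but the approximation \eqref{tropical} is no longer available.

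\item We expect that $\Phi_{h,h'}$ acts on $K$-theory by analytic continuation of the $\Gamma$-series along the path \eqref{path}. Can this be deduced from the description of the Euler pairing in \cite{BHan}?

\item Is there an algebraic description of the Fourier--Mukai kernel of $\Phi$?
\end{itemize}

\end{document}
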